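\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Deg}{Deg}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\MgA}{\overline{\mathcal M}_{g,A}}
\newcommand{\JgA}{\overline{\mathcal J}_{g,A}}
\newcommand{\E}{\mathcal E}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fT}{\mathfrak T}
\newcommand{\fY}{\mathfrak Y}
\newcommand{\wt}{\widetilde}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{question}[thm]{Question}
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
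\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Chow rings of compactified universal Jacobians]{Generators and relations for the Chow rings of compactified universal Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the rational Chow ring of every compactified universal Jacobian stack over the moduli stack of stable pointed curves, in terms of the Chow rings of moduli stacks of curves with more marked points. There is no restriction on the genus, the degree or the stability condition, and the compactification need not be fine. All these rings are quotients of a single algebra, and the only relations are the polynomial identities satisfied by the multidegrees that occur. In particular each stability inequality becomes one explicit polynomial, whose roots are shifted when a wall is crossed. For fine compactifications the same presentation gives the cohomology ring. It also gives the Chow groups of compactified Jacobians of arbitrary families of stable curves.
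\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Fix a genus $g$ and a set $A$ of $n$ markings, with $2g-2+n>0$. The universal Jacobian of degree $d$ has many modular compactifications over $\MgA$. The first is due to Caporaso \cite{Cap}. Melo \cite{Melo} attached three stacks $\JgA^{\E,ss}$, $\JgA^{\E,s}$ and $\JgA^{\E,\sigma}$ to each polarisation $\E$, Kass and Pagani \cite{KP} described the space of polarisations, and Fava, Pagani and Viviani \cite{FPV} classified all modular compactifications, including those that come from no polarisation. The applications proposed in \cite{Melo} rest on intersection theory on these stacks. Melo also asked how they depend on the polarisation, and how their cycle classes change across walls.

The additive side of these questions is well understood in cohomology. The cohomology groups of the fine compactifications do not depend on the stability condition \cite{MSV,PPSW}, and Wu \cite{Wu} extended this to the intersection cohomology of the non-fine ones. The rings are harder. Bae, Maulik, Shen and Yin \cite{BMSY} proved that the cohomology, as an algebra over $H^*(\MgA)$, does depend on the polarisation, although for $n\geq1$ its associated graded for the perverse filtration does not. Bae, Molcho and Pixton \cite{BMP} computed the pushforwards to $\MgA$ of the monomials of low weight in divisor classes. Complete computations exist for the Picard group when $n=0$ \cite{MV}, for the cohomology groups in genus one \cite{PT}, for the Chow and cohomology groups when $g=2$ and $n\leq1$ \cite{Fava}, and for the Chow ring over the locus of smooth hyperelliptic curves \cite{Lar}.

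The aim of this paper is to give generators and a complete set of relations for the Chow ring of each of these compactifications. Chow groups are taken with rational coefficients.

Write $M_k$ for the stack of stable curves of genus $g$ marked by $A\sqcup\{1,\dots,k\}$. The generators are the elements of the \emph{shuffle algebra}
$$S:=\bigoplus_{k\geq0}\CH^*(M_k)_{\mathfrak S_k}.$$
Two classes on $M_k$ and $M_l$ are multiplied by pulling them back to $M_{k+l}$ and intersecting. Let $U$ be an open substack of the stack of rank-$1$ torsion-free sheaves of degree $d$ on stable curves. We assume that $U$ is \emph{combinatorial}, which means that it is defined by a finite list of allowed dual graphs and multidegrees (Definition \ref{D:comb}). All the stacks above are of this kind before rigidification by $\Gm$. To $\alpha\in\CH^*(M_k)$ we attach the class
$$\tau(\alpha):=p_*(\alpha\cdot\xi_1\cdots\xi_k)\in\CH^*(U),$$
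where $\xi_i$ is the first Chern class of the universal sheaf at the $i$-th extra point and $p$ forgets the extra points.

To describe the relations, let $M_\Gamma\to M_k$ be the boundary stratum of a stable graph $\Gamma$ and let $\beta\in\CH^*(M_\Gamma)$. For a vertex $v$, let $y_v$ be the operation of pulling back to the stratum with one more point on $v$. Each polynomial $P$ in the $y_v$ thus gives an element $P(y)\beta$ of $S$. Let $\Deg_U(\Gamma)$ be the finite set of multidegrees on $\Gamma$ that occur in $U$. We prove the following in Theorem \ref{T:main}.

\begin{theoremalpha}\label{T:A}
For every combinatorial open substack $U$, the map $\tau:S\to\CH^*(U)$ is a surjective homomorphism of graded rings. Its kernel is spanned by the elements $P(y)\beta$, where $\beta\in\CH^*(M_\Gamma)$ and $P$ vanishes on $\Deg_U(\Gamma)$. The analogous statement for Chow groups holds after base change to any family of stable curves.
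\end{theoremalpha}

Suppose now that $U=U_m$ is defined by stability inequalities $\deg F_Y\geq m(Y)$, where $Y$ runs through the subcurves that are connected and have connected complement (Example \ref{Ex:Um}). By \cite[Theorem A]{FPV} every modular compactification has this form. Then three families of relations are enough. Call a vertex of genus $0$ a \emph{tail} if it has one half-edge and at most one leg in $A$, and a \emph{bridge} if it has two half-edges and no leg in $A$. Legs are not counted as half-edges.

\begin{theoremalpha}\label{T:B}
The ring $\CH^*(U_m)$ is the quotient of $S$ by the span of the following elements, where $\beta$ is any class on $M_\Gamma$:
\begin{enumerate}[(R1)]
\item $(y_v-d)\beta$, where $\Gamma$ has a single vertex $v$ and no edges;
\item $y_v\beta$ where $v$ is a tail, and $y_v(y_v-1)\beta$ where $v$ is a bridge;
\item $\displaystyle\prod_{j=m(v)}^{d-m(v')}(y_v-j)\,\beta$, where $\Gamma$ has two vertices $v,v'$ and no loops, and neither vertex is a tail or a bridge.
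\end{enumerate}
\end{theoremalpha}

The stability condition enters only through the roots of the polynomials in (R3). For the smooth proper Deligne--Mumford compactifications we deduce the following.

\begin{theoremalpha}\label{T:C}
Let $J$ be a fine compactified universal Jacobian, for instance $\JgA^{\E,\sigma}$. Then $\CH^*(J)$ is the quotient of $S$ by {\rm(R1)--(R3)} and by the ideal generated by $\psi_1\in\CH^1(M_1)$. The ring $H^*(J,\Q)$ has the same presentation, with cohomology in place of Chow groups throughout.
\end{theoremalpha}

These results concern the whole Chow ring, not only its tautological part. They are relative statements: they reduce the Chow rings of compactified Jacobians to those of the stacks $M_k$, which are not known in general. Some input of this kind is unavoidable, since $\CH^*(J)$ contains $\CH^*(\MgA)$.

The model for the statements is the description of the cohomology of moduli of bundles on a fixed smooth curve, with generators due to Atiyah and Bott \cite{AB} and relations coming from the unstable strata \cite{Kir}. For smooth families, the link between cycles on Jacobians and on symmetric powers is classical; see \cite{MP} and its references. For reducible curves, the closest earlier result is the Macdonald formula of Migliorini, Shende and Viviani \cite{MSV}. It compares Hilbert schemes and compactified Jacobians additively, and its correction terms, indexed by splittings of the curve, are reflected in (R3). In the proof we use the class of the diagonal as in \cite{ES,Bea}, and a spreading argument in the style of \cite{BS}.

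\subsection*{Outline of the paper}
Section \ref{S:def} fixes the notation and lists the results that we quote. In section \ref{S:shuffle} we define $\tau$ and show that the relations hold.

Section \ref{S:single} is the core of the paper. There we prove Theorem \ref{T:A} over a single stable curve. We first bring cycles on configuration spaces of the normalisation to a normal form, which identifies them with an explicit polynomial ring, and then we glue along the nodes.

In section \ref{S:global} we pass from single curves to families. Injectivity is not a fibrewise property, so we approximate $U$ by smooth proper spaces of stable pairs and obtain a splitting of $\tau$ from their diagonals. We then prove Theorems \ref{T:B} and \ref{T:C}, and close with wall crossing and an open question.

\section{Definitions and notations}\label{S:def}

We work over $\mathbb C$ and write $M:=M_0=\MgA$.

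\subsection{Sheaves and quasistable curves}

Let $\fT$ be the stack of pairs $(X,F)$, where $X$ is a stable $A$-pointed curve of genus $g$ and $F$ is a rank-$1$ torsion-free sheaf of degree $d$. We do not rigidify it, and $F$ need not be simple. For a subcurve $Y\subset X$ with complement $Y^c$, we set $k_Y:=|Y\cap Y^c|$, we denote by $F_Y$ the torsion-free quotient of $F|_Y$, and we put $F^Y:=\ker(F\to F_{Y^c})$. We call $Y$ \emph{biconnected} if $Y$ and $Y^c$ are non-empty and connected.

A \emph{quasistable} curve $C$ is obtained from a stable curve $X$ by replacing some nodes by smooth rational curves, called \emph{exceptional}.

\begin{fact}[\cite{EP}]\label{F:EP}
Pushforward along $C\to X$ identifies $\fT$ with the stack of pairs $(C,L)$, where $C$ is quasistable and $L$ is a line bundle of degree $d$ having degree $1$ on each exceptional curve.
\end{fact}

Here $\deg F_Y$ is the degree of $L$ on the preimage of $Y$, with the exceptional curves over $Y\cap Y^c$ left out. By Fact \ref{F:EP}, $\fT$ is smooth over the stack $\fM_{g,A}$ of prestable curves. The \emph{type} of $(C,L)$ is the dual graph of $C$ together with the multidegree of $L$.

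\begin{defi}\label{D:comb}
An open substack $U\subset\fT$ is \emph{combinatorial} if it consists of all the points whose type belongs to some finite set.
\end{defi}

\begin{ex}\label{Ex:Um}
Let $m$ assign an integer to each biconnected subcurve $Y$, depending only on $k_Y$, the genus of $Y$ and the markings on $Y$. Let $U_m$ be the locus where $\deg F_Y\geq m(Y)$ for all biconnected $Y$. It is open, because $\deg F_Y$ can only drop under specialisation, and it is combinatorial. By \cite[Theorem A]{FPV}, every open substack of $\fT$ with a proper relative good moduli space over $M$ is some $U_m$. A \emph{fine} compactified universal Jacobian is the $\Gm$-rigidification of such a $U_m$ all of whose sheaves are simple.

Let $\E$ be a polarisation, with the numbers $q_Y^\E$ of \cite{Melo}, and let $\sigma$ be a marking. Quasistability can be tested on biconnected subcurves \cite{MRV}. So $\JgA^{\E,\sigma}$ is the rigidification of $U_m$ for
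\begin{equation}\label{E:melo}
m(Y)=\begin{cases}\lfloor q^\E_Y-k_Y/2\rfloor+1&\text{if }\sigma\in Y,\\ \lceil q^\E_Y-k_Y/2\rceil&\text{otherwise.}\end{cases}
\end{equation}
Simplicity depends only on the type, so $\JgA^{\E,ss}$ and $\JgA^{\E,s}$ are also rigidifications of combinatorial open substacks.
\end{ex}

\subsection{Extra points and boundary strata}

Let $U$ be combinatorial. Set $U_0:=U$ and let $U_{k+1}$ be the universal curve over $U_k$. By Knudsen's stabilisation, $U_k$ carries a prestable curve marked by $A\sqcup\{1,\dots,k\}$. We still write $L$ for the pullback of the universal line bundle to this curve, and $\xi_i$ for the first Chern class of $L$ along the $i$-th extra section. The group $\mathfrak S_k$ acts on $U_k$. There are morphisms
$$p:U_k\to U,\qquad q:U_k\to M_k.$$
The first is flat and projective. The second is flat, because $U_k$ is smooth over the stack $\fM$ of prestable curves with these markings and stabilisation is flat \cite{Beh}.

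Let $\Gamma$ be a stable graph with legs $A\sqcup\{1,\dots,k\}$, and let $M_\Gamma\to M_k$ and $\fM_\Gamma\to\fM$ be the gluing morphisms. The degrees of $L$ on the curves attached to the vertices give a decomposition
$$U_\Gamma:=U_k\times_{\fM}\fM_\Gamma=\coprod_{\delta\in\Z^{V(\Gamma)}}U_{\Gamma,\delta}.$$
Each $U_{\Gamma,\delta}$ has a proper representable morphism $p_\delta$ to $U$ and a flat morphism $q_\delta$ to $M_\Gamma$. The morphism
\begin{equation}\label{E:birat}
U_\Gamma\to U_k\times_{M_k}M_\Gamma
\end{equation}
is finite and birational, since it is an isomorphism where no exceptional curve lies over an edge of $\Gamma$. We set
$$\Deg_U(\Gamma):=\{\delta\,:\,U_{\Gamma,\delta}\neq\emptyset\}.$$
The curves with dual graph exactly $\Gamma$ are dense in $U_{\Gamma,\delta}$. So $\Deg_U(\Gamma)$ is the set of multidegrees of the points of $U_k$ with dual graph $\Gamma$.

A connected set $Z$ of vertices is called a tail, or a bridge, if it becomes one when contracted to a single vertex. When the extra points are forgotten, a tail is contracted to a point, and a bridge is contracted to a point or to one exceptional curve. Hence, for $\delta\in\Deg_U(\Gamma)$,
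\begin{equation}\label{E:tails}
\delta(Z)=0\ \text{ if $Z$ is a tail},\qquad\delta(Z)\in\{0,1\}\ \text{ if $Z$ is a bridge}.
\end{equation}

\subsection{Chow groups}

The stacks whose Chow groups we use are disjoint unions of quotient stacks, and we follow \cite{EG}. We use excision and homotopy invariance freely. They imply that the Chow groups of a $\Gm$-torsor are those of its base modulo the first Chern class. We also need the following facts.

\begin{fact}\label{F:chow}
\begin{enumerate}[(i)]
\item {\rm\cite[Theorem 1.8]{Kim}} If $Y\to Z$ is finite and surjective, then
$$\CH_*(Y\times_ZY)\to\CH_*(Y)\to\CH_*(Z)\to0$$
is exact, the first map being the difference of the two pushforwards.
\item {\rm\cite[Proposition 17.4.2]{Ful}} If $Y$ is smooth, classes in $\CH_*(Z)$ correspond bijectively to bivariant classes for a given morphism $Z\to Y$. When this morphism is flat, $[Z]$ corresponds to flat pullback.
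\item {\rm\cite{Keel}} The group $\CH_*(Y\times\Mb_{0,r})$ is spanned by products of classes on $Y$ with classes of strata. For four markings $a,b,c,e$ of $\Mb_{0,r}$ one has $(ab|ce)=(ac|be)$, where $(ab|ce)$ is the sum of the boundary divisors separating $a,b$ from $c,e$.
\item {\rm\cite{Kun,Sch}} Let $C$ be a smooth projective curve with a base point. The first Chern class of the normalised Poincar\'e bundle gives an isomorphism of Chow motives $h^1(C)\cong h^1(J(C))$. For an abelian variety $B$, the intersection product gives $\bigoplus_k\Sym^kh^1(B)\cong h(B)$.
\end{enumerate}
\end{fact}

\section{The shuffle algebra and its relations}\label{S:shuffle}

Let $T\to M$ be a representable morphism of finite type, or a geometric point. For a stack $Y$ over $M$ write $Y_T:=Y\times_MT$. Set
$$S(T):=\bigoplus_{k\geq0}\CH_*(M_{k,T})_{\mathfrak S_k},$$
so that $S(M)=S$, and define
$$\tau:S(T)\to\CH_*(U_T),\qquad\tau(\alpha):=p_*(\xi_1\cdots\xi_k\cap q^*\alpha)\quad\text{for }\alpha\in\CH_*(M_{k,T}).$$

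\begin{lem}\label{L:ring}
The map $\tau:S\to\CH^*(U)$ is a ring homomorphism and preserves codimension.
\end{lem}

\begin{proof}
The morphism $U_{k+l}\to U_k\times_UU_l$ is proper and birational, and the classes $\xi_i$ are compatible with pullback. Multiplicativity follows from the projection formula and flat base change. Codimension is preserved because $p$ has relative dimension $k$.
\end{proof}

Let $\beta\in\CH_*(M_{\Gamma,T})$. Given a monomial $\prod y_v^{a_v}$, let $\Gamma'$ be obtained from $\Gamma$ by adding $a_v$ new legs at each vertex $v$. We define $\prod y_v^{a_v}\beta\in S(T)$ by pulling $\beta$ back to $M_{\Gamma',T}$ and pushing forward along the gluing morphism. By linearity this defines $P(y)\beta$ for every polynomial $P$.

\begin{rem}\label{R:contract}
For a set $Z$ of vertices write $y_Z:=\sum_{v\in Z}y_v$. Suppose that a contraction $\Gamma\to\Gamma_0$ has fibre $Z$ over a vertex $w$. Over $M_\Gamma$, the universal curve of $w$ is the union of the universal curves of the vertices in $Z$. Therefore pushforward along $M_\Gamma\to M_{\Gamma_0}$ turns $y_Z$ into $y_w$.
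\end{rem}

\begin{defi}
We denote by $R_U(T)\subset S(T)$ the span of the elements $P(y)\beta$, where $\Gamma$ is any stable graph as above, $\beta\in\CH_*(M_{\Gamma,T})$, and $P$ vanishes on $\Deg_U(\Gamma)$.
\end{defi}

\begin{prop}\label{P:degree}
Set $\tau_\delta(\beta):=p_{\delta*}(\xi_1\cdots\xi_k\cap q_\delta^*\beta)$. Then
\begin{equation}\label{E:degree}
\tau(P(y)\beta)=\sum_{\delta\in\Deg_U(\Gamma)}P(\delta)\,\tau_\delta(\beta).
\end{equation}
In particular $\tau$ vanishes on $R_U(T)$.
\end{prop}

\begin{proof}
The source and target of \eqref{E:birat} are flat over the smooth stack $M_\Gamma$, and \eqref{E:birat} preserves fundamental classes. By Fact \ref{F:chow}(ii), flat pullback to the source followed by pushforward equals flat pullback to the target, after any base change. This gives \eqref{E:degree} for $P=1$.

If $\Gamma'$ is $\Gamma$ with one more leg at $v$, then $U_{\Gamma',\delta}\to U_{\Gamma,\delta}$ is the universal curve of $v$. The new class $\xi_{k+1}$ has degree $\delta(v)$ on its fibres, and all other factors are pullbacks. So each application of $y_v$ multiplies $\tau_\delta$ by $\delta(v)$.
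\end{proof}

\begin{ex}
Let $D_{i,j}$ be the boundary divisor with a rational tail carrying exactly the points $i$ and $j$. For $a\in A$, the class $D_{a,1}$ on $M_1$ is sent to $c_1(L)$ along the marking $a$. The class $-\frac12D_{1,2}$ on $M_2$ is sent to the theta class $-\frac12p_*(\xi_1^2)$. By \eqref{E:degree} and interpolation, the class of a single multidegree stratum over $M_\Gamma$ is $\tau(P(y)[M_\Gamma])$ for a suitable $P$.
\end{ex}

\section{The presentation over a single curve}\label{S:single}

In this section $X$ is a stable $A$-pointed curve over an algebraically closed extension of $\mathbb C$, regarded as a geometric point of $M$.

If $U\subset U'$ are combinatorial and $\delta\in\Deg_{U'}(\Gamma)\setminus\Deg_U(\Gamma)$, then $U'_{\Gamma,\delta}$ maps into the closed substack $U'\setminus U$. So the corresponding classes $\tau_\delta(\beta)$ are defined on $U'\setminus U$. We call them \emph{unstable classes}. Our goal is the following.

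\begin{prop}\label{P:single}
\begin{enumerate}[(i)]
\item The map $\tau:S(X)/R_U(X)\to\CH_*(U_X)$ is an isomorphism.
\item The unstable classes span $\CH_*((U'\setminus U)_X)$.
\end{enumerate}
\end{prop}

\subsection{Configurations on the normalisation}

Let $\wt X=\coprod_{v\in V}X_v$ be the normalisation of $X$, and let $H\subset\wt X$ be the set of points over the nodes. For $h\in H$, let $h'$ be the other point over the same node. Regard $\wt X$ as a disconnected stable curve marked by $A\sqcup H$. Let $\wt X[k]$ be the smooth projective variety of stable configurations of $k$ further points on it, in the manner of \cite{FM}. There are a birational morphism and a finite surjective morphism
$$\mu:\wt X[k]\to\wt X^k,\qquad\nu:\wt X[k]\to M_{k,X}.$$
Set $\wt S:=\bigoplus_k\CH_*(\wt X[k])_{\mathfrak S_k}$. Then $\nu_*:\wt S\to S(X)$ is surjective.

A boundary stratum of $\wt X[k]$ is described by rooted trees of rational curves attached to $\wt X$. Each tree carries at most one point of $A\sqcup H$. In a tree carrying $h\in H$, the vertices on the path from the root to $h$ form the \emph{chain} at $h$. All other vertices of all trees are called \emph{lateral}. A \emph{branch} at a vertex is a leg or a subtree leading away from the root.

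Let $N\subset\wt S$ be spanned by the following elements, where $\beta$ is any class on a boundary stratum:
\begin{itemize}
\item $y_Z\beta$, where $Z$ consists of a lateral vertex and all the vertices above it;
\item $y_Z(y_Z-1)\beta$, where $Z$ consists of consecutive vertices of a chain and the lateral vertices hanging from them.
\end{itemize}
By \eqref{E:tails} we have $\nu_*N\subset R_U(X)$. Taking differences, we see that $y_w\beta\in N$ for each single lateral vertex $w$.

A chain without lateral vertices is recorded by a \emph{word} $(r_1)\cdots(r_l)$, where $r_i\geq1$ is the number of extra points on the $i$-th vertex. In a cycle class, the letter $(r)$ stands for the fundamental class of $\Mb_{0,r+2}$. Let
$$O_h,\ B_h:\wt S\to\wt S$$
be the operations that glue the letter $(1)$, respectively $(2)$, at the point $h$ and move $h$ to the new component. They preserve $N$, and operations at different points commute. A \emph{standard class} is a class of the form
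\begin{equation}\label{E:standard}
\Big(\prod_{h\in W}O_h^{j_h}B_h\Big)\mu^*\lambda,\qquad W\subset H,\quad j_h\geq0,\quad\lambda\in\CH_*(\wt X^k)_{\mathfrak S_k}.
\end{equation}

In the next lemma, a \emph{tree class} is a class $a\times t$, where $t$ is the fundamental class of the product of the spaces $\Mb_{0,r}$ attached to the vertices of the trees of a stratum, and $a$ is any class on the remaining factor.

\begin{lem}\label{L:trees}
\begin{enumerate}[(i)]
\item A tree class with a lateral vertex of valence at least $4$ lies in $N$.
\item Modulo $N$, a tree class is a combination of tree classes with the same $\dim t$ in which every tree carrying a point of $H$ is a word.
\item Modulo $N$, a letter $(r)$ with $r\geq2$ can be replaced by $(2)$. A class containing the subword $(2)(1)^j(2)$, with $j\geq0$, lies in $N$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $w$ be such a vertex, and choose a branch at $w$ containing no point of $A$. We argue by induction, first on the number of legs above $w$ and then on the number of legs in the chosen branch. If the branch is a leg, the class has the form $y_w\beta$, because $w$ is still stable without that leg.

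Otherwise the branch starts with a vertex $u$. By the first induction we may assume that $u$ is trivalent, with branches $a$ and $b$. Let $c$ be another branch at $w$ and let $e$ be the half-edge of $w$ leading to the root. Merge $u$ and $w$, and apply the relation $(ab|ce)=(bc|ae)$ at the merged vertex. In each term the upper of the two new vertices is lateral, and it has fewer legs above it than $w$ has. The terms in which it has valence at least $4$ therefore lie in $N$. Two terms remain. One is the given class. In the other, the lower vertex has the same valence and the same legs above it as $w$, and has the smaller branch $a$. This term lies in $N$ by the second induction.

(ii) By (i) we may assume that all lateral vertices are trivalent. Let $u$ be one of them, with branches $a,b$, adjacent to a chain vertex $w$. Let $e,f$ be the two directions of the chain at $w$. Merge $u$ and $w$ and apply $(ab|ef)=(ae|bf)$. By (i), the left side is the given class modulo $N$. On the right side both new vertices lie on the chain, so the number of lateral vertices has dropped.

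(iii) Applying $y(y-1)$ to the letter $(r)$ gives $(r+2)-(r+1)$, which proves the first claim. Next apply $y_Z(y_Z-1)$ to a subword $(1)^{j+2}$. The terms $y_w(y_w-1)$ lie in $N$. What remains is twice the sum of all the words obtained by turning two of the letters into $(2)$. By induction on $j$, all of these except $(2)(1)^j(2)$ lie in $N$, and so this one does too.
\end{proof}

\begin{lem}\label{L:span}
The standard classes span $\wt S/N$.
\end{lem}

\begin{proof}
We use induction on $k$. A class $\alpha$ on $\wt X[k]$ differs from $\mu^*\mu_*\alpha$ by an element of $\ker\mu_*$. The geometric fibres of $\mu$ are products of spaces $\Mb_{0,r}$, so they have $\CH_0=\Q$. It follows that $\ker\mu_*$ is spanned by subvarieties $D$ with $\dim\mu(D)<\dim D$. Indeed, modulo such subvarieties, an inverse to $\mu_*$ is given by choosing a multisection over each subvariety of $\wt X^k$ and dividing by its degree.

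The coincidences among the points at the generic point of $\mu(D)$ determine a stratum containing $D$. This stratum is the product of a component of some $\wt X[k']$ with spaces $\Mb_{0,r}$. The projection of $D$ to the first factor has dimension $\dim\mu(D)$, so $[D]$ pushes forward to zero there. By Fact \ref{F:chow}(iii), $[D]$ is a combination of tree classes with $\dim t>0$.

By Lemma \ref{L:trees}(i) and (ii), we may assume that in each of them some word contains a letter $(r)$ with $r\geq2$. Take the last such letter of that word and replace it by $(2)$. The class becomes $O_h^jB_h\alpha'$, where $\alpha'$ has fewer points. By induction we may take $\alpha'$ to be a standard class, with set $W$. If $h\notin W$ the result is standard. If $h\in W$ it lies in $N$ by Lemma \ref{L:trees}(iii).
\end{proof}

\subsection{Line bundles on the normalisation}

Let $\fP$ be the stack of pairs $(C,L)$ of the following kind. The curve $C$ is obtained from $\wt X$ by attaching an exceptional $\mathbb P^1$ at some of the points $h\in H$ and moving $h$ onto it. The line bundle $L$ has degree $1$ on each exceptional curve, and is otherwise arbitrary.

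The stack of such curves is $[\mathbb A^1/\Gm]^H$. Let $E_h$ be the divisor on which there is an exceptional curve at $h$, and let $e_h$ be its class. For $W\subset H$ put $E_W:=\bigcap_{h\in W}E_h$ and $e_W:=\prod_{h\in W}e_h$. The universal curve is the blow-up of the trivial family along the loci $\{h\}\times E_h$. Twisting $L$ by the exceptional divisors gives the pullback of a line bundle $L_0$ on the trivial family. Hence $\fP$ is the product of $[\mathbb A^1/\Gm]^H$ with the Picard stack of $\wt X$.

Choose an unmarked base point $x_v$ on each $X_v$, and let $J_0:=\prod_vJ(X_v)$. The component of $\fP$ on which $L_0$ has multidegree $\delta\in\Z^V$ is
$$\fP_\delta\cong J_0\times B\Gm^V\times[\mathbb A^1/\Gm]^H,\qquad\CH^*(\fP_\delta)=\CH^*(J_0)[u_v,e_h],$$
where $u_v$ is the class of $L_0$ at $x_v$. Writing $y_v$ for the function $\delta\mapsto\delta(v)$, we obtain subrings
$$\Lambda_0:=\CH^*(J_0)[y_v,u_v:v\in V]\ \subset\ \Lambda:=\Lambda_0[e_h:h\in H]\ \subset\ \prod_\delta\CH^*(\fP_\delta).$$

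Let $\xi_h$ be the class of $L$ at $h$. Since the section $h$ meets the exceptional divisor transversally over $E_h$,
\begin{equation}\label{E:xih}
\xi_h+e_h\in\Lambda_0.
\end{equation}
Deleting the exceptional curves at the points of $W$ defines a morphism $\rho_W:E_W\to\fP$, which replaces $L_0$ by $L_0(-\sum_{h\in W}h)$. Let $t_h$ be the ring endomorphism of $\Lambda$ that acts on $\Lambda_0$ by the automorphism induced by $L_0\mapsto L_0(-h)$, sends $e_h$ to $0$, and fixes the other $e$'s. Then $\rho_h^*f$ is the restriction of $t_hf$ to $E_h$.

As in section \ref{S:def}, we add $k$ points to the universal curve over $\fP$ and obtain $p:\fP_k\to\fP$ and $q:\fP_k\to\wt X[k]$. The formula that defines $\tau$ gives a map
$$\wt\tau:\wt S\to\prod_\delta\CH^*(\fP_\delta).$$
Formulas \eqref{E:tails} and \eqref{E:degree} hold for $\wt\tau$, with the same proofs. In particular $\wt\tau(N)=0$.

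\begin{lem}\label{L:formulas}
\begin{enumerate}[(i)]
\item The map $\wt\tau\mu^*$ is an isomorphism from $\bigoplus_k\CH_*(\wt X^k)_{\mathfrak S_k}$ onto $\Lambda_0$.
\item If $\wt\tau(\alpha)=f\in\Lambda$, then
$$\wt\tau(B_h\alpha)=e_h\,t_hf,\qquad\wt\tau(O_h\alpha)=\xi_hf+e_h\,t_hf.$$
\end{enumerate}
\end{lem}

\begin{proof}
(i) Push $\xi_1\cdots\xi_k$ forward to $\wt X^k\times\fP$, one factor at a time. The exceptional divisors push forward to zero, so we get the product of the $k$ pullbacks of $c_1(L_0)$. On $X_v\times\fP_\delta$ we have
$$c_1(L_0)=\delta(v)[x_v]+\ell_v+u_v,$$
where $\ell_v$ is the class of the normalised Poincar\'e bundle. Decompose each factor of $\wt X^k$ by means of $h(X_v)=h^0\oplus h^1\oplus h^2$. A factor $h^0(X_v)$ contributes $y_v$, a factor $h^2(X_v)$ contributes $u_v$, and $h^1(X_v)$ pairs only with $\ell_v$. Thus the source is the polynomial module in these two sets of variables over $\bigoplus_k\CH(\Sym^kh^1(\wt X))$. By Fact \ref{F:chow}(iv), the latter maps isomorphically onto $\CH^*(J_0)$.

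(ii) Apply \eqref{E:degree}, with $P=1$, to the stratum with one new vertex $w$ carrying $h$ and $r$ new points, where $r=1$ or $2$. The degree of $L$ on $w$ is $0$ or $1$.

In degree $0$ the stratum is $\fP_k\times\Mb_{0,r+2}$ and the new classes $\xi$ all equal $\xi_h$. The contribution is $\xi_hf$ if $r=1$, and zero if $r=2$.

In degree $1$ the stratum lies over $E_h$. It is the fibre product over $E_h$ of the pullback of $\fP_k$ under $\rho_h$ with the space of $r$ points on the exceptional curve. On the fibres of the latter, the product of the new classes $\xi$ has degree $1$. So the contribution is the pushforward of $\rho_h^*f$ from $E_h$, which is $e_h\,t_hf$.
\end{proof}

\begin{prop}\label{P:free}
The map $\wt\tau$ induces an isomorphism $\wt S/N\cong\Lambda$. For $W_0\subset H$, the ideal $e_{W_0}\Lambda$ is spanned by the images of the standard classes with $W\supset W_0$.
\end{prop}

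\begin{proof}
By Lemma \ref{L:formulas} and \eqref{E:xih}, the class \eqref{E:standard} is sent to
$$\Big(\prod_{h\in W}t_h\Big)(\wt\tau\mu^*\lambda)\cdot\prod_{h\in W}e_h(c_h-e_h)^{j_h},$$
where the $c_h\in\Lambda_0$ do not depend on $\lambda$ or on the $j_h$. For fixed $W$, the second factors form a basis of the $\Lambda_0$-module $e_W\Lambda_0[e_h:h\in W]$. The ring $\Lambda$ is the direct sum of these modules. So the direct sum, over all $W$ and $(j_h)$, of copies of the space of $\lambda$'s maps isomorphically onto $\Lambda$. By Lemma \ref{L:span} it also surjects onto $\wt S/N$. Both statements follow.
\end{proof}

\subsection{Gluing the nodes}

Let $\fY$ be the stack of points of $U_X$ together with an assignment of each exceptional curve to one of the two branches of the corresponding node. It is the fibre of $U_{\Gamma_X}\to M_{\Gamma_X}$ over $\wt X$, where $\Gamma_X$ is the dual graph of $X$. The morphism $\eta:\fY\to U_X$ is finite and surjective.

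Cutting the nodes gives a morphism $\fY\to\fP$. It identifies $\fY$ with an open substack of the torus torsor over $\fP$ that parametrises isomorphisms $L_h\cong L_{h'}$, one for each node. Say that $(\delta,W)$ is \emph{allowed} if $W$ contains no pair $\{h,h'\}$ and the general point of $E_W\cap\fP_\delta$ glues to a point of $U$. Then $\fY$ is the complement of the preimages of the $E_W\cap\fP_\delta$ with $(\delta,W)$ not allowed.

Let $\mathrm{res}:\Lambda\to\CH^*(\fY)$ be the pullback. Apply \eqref{E:degree}, with $P=1$, to the graphs obtained by adding legs to $\Gamma_X$. By flat base change along $\fY\to\fP$ we get
\begin{equation}\label{E:square}
\tau\circ\nu_*=\eta_*\circ\mathrm{res}\circ\wt\tau.
\end{equation}

\begin{lem}\label{L:res}
\begin{enumerate}[(i)]
\item For $W\subset H$, the pullback $\rho_W^*:\Lambda\to\CH^*(\fY|_{E_W})$ is surjective. In particular $\mathrm{res}$ is surjective.
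\item The ideal $\ker(\mathrm{res})$ is generated by the classes $\xi_h-\xi_{h'}$ and the classes $e_WG(y)$, where the polynomial $G$ vanishes at every $\delta$ such that $(\delta,W)$ is allowed.
\item The kernel of $\eta_*$ is spanned by the classes $\mathrm{res}\,\wt\tau(B_h\alpha-B_{h'}\alpha)$ with $\alpha\in\wt S$.
\end{enumerate}
\end{lem}

\begin{proof}
Only finitely many $\delta$ occur on $\fY$. By interpolation, the quotient of $\Lambda$ by the classes in (ii) with $W=\emptyset$ is the product of the corresponding rings $\CH^*(\fP_\delta)$. Now (ii) follows from the formula for torsors and from excision, since the Chow ring of each $E_W\cap\fP_\delta$ is a quotient of $\CH^*(\fP_\delta)$.

An exceptional curve, with its line bundle and its two gluing isomorphisms, is determined up to unique isomorphism by the two lines to which it is glued. So $\rho_W$ identifies $\fY|_{E_W}$ with an open substack of a torus torsor over $\fP$, namely the torsor of gluings at the nodes that do not meet $W$. This proves (i).

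A point of $\fY\times_{U_X}\fY$ is a point of $U_X$ with two assignments, and one passes from the first to the second by changing one node at a time. By Fact \ref{F:chow}(i), $\ker\eta_*$ is therefore spanned by the differences of the two pushforwards of classes on $\fY|_{E_h}\cong\fY|_{E_{h'}}$. This isomorphism identifies $\rho_h$ with $\rho_{h'}$. By (i) and Proposition \ref{P:free}, each such class is $\rho_h^*\wt\tau(\alpha)$ for some $\alpha$. By Lemma \ref{L:formulas}(ii), its two pushforwards are $\mathrm{res}\,\wt\tau(B_h\alpha)$ and $\mathrm{res}\,\wt\tau(B_{h'}\alpha)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:single}]
(i) The three maps on the right of \eqref{E:square} are surjective, so $\tau$ is surjective. Put $\wt R:=\nu_*^{-1}R_U(X)$. It contains $N=\ker\wt\tau$. For injectivity it is therefore enough to prove that
$$\ker(\eta_*\circ\mathrm{res})\subset\wt\tau(\wt R).$$
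A letter inserted at a node can be regarded as glued to either branch, so
$$\nu_*O_h=\nu_*O_{h'},\qquad\nu_*B_h=\nu_*B_{h'}.$$
By Lemma \ref{L:res}(iii), it remains to show that $\ker(\mathrm{res})\subset\wt\tau(\wt R)$. We treat the multiples of the two kinds of generators in Lemma \ref{L:res}(ii). For the first kind,
$$(\xi_h-\xi_{h'})\,\wt\tau(\alpha)=\wt\tau\big((O_h-B_h-O_{h'}+B_{h'})\alpha\big),$$
and the class on the right comes from $\ker\nu_*$.

For the second kind, Proposition \ref{P:free} reduces us to $G(y)\,\wt\tau(\alpha)$, where $\alpha$ is a standard class with a word $(2)(1)^{j_h}$ at each $h\in W$. We may assume that $\alpha$ lies on one component of $\wt X[k]$. Contract each of these words to a single bridge $w_h$. Then $\alpha$ is the pushforward of a class $\beta$ on a stratum whose glued graph $\Gamma$ has vertex set $V\sqcup\{w_h:h\in W\}$. Set
$$P:=G(y')\prod_{h\in W}y_{w_h},\qquad y'_v:=y_v+\sum_{h\in W\cap X_v}y_{w_h}.$$
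Consider a point of $\Deg_U(\Gamma)$ at which no $y_{w_h}$ vanishes. By \eqref{E:tails} they all equal $1$, so $(y',W)$ is allowed and $G(y')=0$. Thus $P$ vanishes on $\Deg_U(\Gamma)$, and $P(y)\beta\in\wt R$.

Now compute $\wt\tau(P(y)\beta)$ by \eqref{E:degree}. A multidegree that is $0$ on some $w_h$ contributes nothing, because the factor $\Mb_{0,4}$ of the letter $(2)$ is then contracted and the classes $\xi$ are constant along it. On the other multidegrees $P=G(y')$, and $y'$ is the multidegree of $L_0$. Hence $\wt\tau(P(y)\beta)=G(y)\,\wt\tau(\alpha)$, as required.

(ii) Let $\fY'$ be the analogue of $\fY$ for $U'$. The stack $(U'\setminus U)_X$ is covered by the finite images of the stacks $\fY'|_{E_W\cap\fP_\delta}$, where $(\delta,W)$ is allowed for $U'$ but not for $U$. By Lemma \ref{L:res}(i), the Chow ring of such a stack is spanned by classes $\rho_W^*\wt\tau(\alpha)$, with $\alpha$ on one component of some $\wt X[k]$.

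Regard $\prod_{h\in W}B_h\alpha$ as a class $\beta$ on a stratum whose graph $\Gamma$ has a bridge at each $h\in W$. Let $\delta'$ be the multidegree on $\Gamma$ that is $1$ on these bridges and $\delta(v)-|W\cap X_v|$ on $v\in V$. Then $\delta'\in\Deg_{U'}(\Gamma)\setminus\Deg_U(\Gamma)$. The computation in degree $1$ in the proof of Lemma \ref{L:formulas}(ii) takes place over $E_W$. It shows that the unstable class $\tau_{\delta'}(\beta)$ is the pushforward of $\rho_W^*\wt\tau(\alpha)$ from $\fY'|_{E_W\cap\fP_\delta}$.
\end{proof}

\section{The presentation over $\MgA$}\label{S:global}

\subsection{From fibres to families}

Suppose that $Y\to M$ has a fixed relative dimension $r$; for $Y=M_\Gamma$ we mean $r=\dim M_\Gamma-\dim M$. We say that a class in $\CH_{j+r}(Y_T)$ has \emph{level} $j$. The map $\tau$ preserves the level, and $R_U(T)$ is a graded subspace of $S(T)$.

By a \emph{theory} we mean an assignment $T\mapsto\Phi(T)$ that is the cokernel of a natural map between direct sums of groups $\CH_*(Y_T)$, preserving the level. Here natural means compatible with proper pushforward and flat pullback in $T$. Examples are $S/R_U$ and the cokernel of $\tau$. Theories inherit the right exact excision sequence.

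\begin{lem}\label{L:spread}
Let $u$ be a natural endomorphism of a theory $\Phi$ preserving the level, and let $b\geq0$. Suppose that $u$ vanishes in levels $\geq-b$ at every geometric point. Then $u^{\dim T+1}$ vanishes on $\Phi(T)$ in levels $\geq\dim T-b$. In particular, a theory that vanishes at all geometric points is zero.
\end{lem}

\begin{proof}
We use induction on $\dim T$. The group $\Phi(T)$ is spanned by pushforwards from integral schemes finite over $T$, so we may assume that $T$ is an integral scheme. Let $x$ have level $j\geq\dim T-b$. Its restriction to the geometric generic point has level $j-\dim T\geq-b$, so $u(x)$ vanishes there. As the coefficients are rational, $u(x)$ vanishes at the generic point, and hence on a dense open set. So it comes from a closed subset of smaller dimension, to which the induction applies. For the last statement take $u=\mathrm{id}$ and let $b$ grow.
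\end{proof}

Combining this with Proposition \ref{P:single} we obtain the following.

\begin{prop}\label{P:surj}
For every $T$, the map $\tau:S(T)\to\CH_*(U_T)$ is surjective, and the unstable classes span $\CH_*((U'\setminus U)_T)$. \qed
\end{prop}

\subsection{Approximation by stable pairs}

Let $\omega_A$ be the dualising sheaf twisted by the markings in $A$. For a subcurve $Y$ put $r_Y:=\deg_Y\omega_A/\deg\omega_A$, and set $\chi:=d+1-g$. Let $c>0$ be rational and such that neither $r_Y(\chi+c)$ nor $r_Y(\chi+c)-c$ is an integer, for each of the finitely many values $0<r_Y<1$. Define
$$U^c:=\{(X,F)\in\fT\,:\,\chi(F^Y)<r_Y(\chi+c)\ \text{ for all }\emptyset\neq Y\subsetneq X\}.$$
This is a combinatorial open substack, and any given $U$ lies in $U^c$ for large $c$.

\begin{lem}\label{L:pairs}
For each $b\geq0$ there are a vector bundle over $U^c$ and an open substack $Q$ of its total space such that $Q\to M$ is representable and proper, and the complement of $Q$ has codimension greater than $b$ in every fibre of the bundle.
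\end{lem}

\begin{proof}
For large $l$, the spaces $H^0(X,F\otimes\omega_A^l)$ form a vector bundle over $U^c$. Let $Q$ consist of the pairs $(F,s)$ with $s\neq0$ and such that
$$\chi(F^Y)+c<r_Y(\chi+c)$$
whenever $s$ is a section of $F^Y\otimes\omega_A^l$ with $Y\neq X$. The complement of $Q$ lies in the union of the subspaces $H^0(F^Y\otimes\omega_A^l)$ with $Y\neq X$. Their codimensions $\chi(F_{Y^c}\otimes\omega_A^l)$ tend to infinity with $l$, uniformly on $U^c$.

The saturated subsheaves of $F$ are the $F^Y$, and twisting by $\omega_A^l$ shifts all slopes by the same amount. So the two sets of inequalities say exactly that $(\mathbb Cs,F\otimes\omega_A^l)$ is a stable coherent system for the parameter $c$. By the choice of $c$ there are no strictly semistable ones. By Le Potier \cite[\S4]{LP}, stability is open, stable systems have only scalar automorphisms, and semistable systems on $\mathbb P^N$ with fixed invariants have a projective moduli space; see \cite{He} for the relative version. Locally on $M$, embed the universal curve in $\mathbb P^N$ by a power of $\omega_A$. Being a sheaf of rank $1$ on the given curve is a closed condition. Hence $Q\to M$ is representable and proper.
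\end{proof}

\subsection{The main theorem}

Together with Lemma \ref{L:ring}, the next result proves Theorem \ref{T:A}.

\begin{thm}\label{T:main}
For every combinatorial $U$ and every $T$, the map $\tau$ induces an isomorphism
$$S(T)/R_U(T)\cong\CH_*(U_T).$$
\end{thm}

\begin{proof}
By Propositions \ref{P:degree} and \ref{P:surj}, only injectivity is left.

Suppose first that $U=U^c$. Fix $b$ and take $Q$ as in Lemma \ref{L:pairs}. It is a smooth Deligne--Mumford stack. The pullback $\CH_*(U_T)\to\CH_*(Q_T)$ is surjective for all $T$, and at a geometric point it is injective in levels $\geq-b$. Let $\tau_Q:S(T)\to\CH_*(Q_T)$ be its composite with $\tau$.

Take $T=Q$. Since $\tau_Q$ is surjective, there is a homogeneous $s\in S(Q)$ such that $\tau_Q(s)$ is the class of the diagonal in $Q\times_MQ$. As $Q$ is smooth, Fact \ref{F:chow}(ii) turns $s$ into an operation $\CH_*(Q_T)\to S(Q_T)$ for every $T$. Pushing forward along the proper morphism $Q_T\to T$ gives a natural map
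$$s_*:\CH_*(Q_T)\to S(T).$$
The map $\tau_Q$ is built from flat pullbacks, Chern classes and proper pushforwards. So $\tau_Qs_*$ is the operation defined in the same way by $\tau_Q(s)$, which is the identity.

Put $u:=\mathrm{id}-s_*\tau_Q$. It preserves the level, its image lies in $\ker\tau_Q$, and it is the identity on $\ker\tau$. In particular it acts on $S/R_U$. By Proposition \ref{P:single}(i), this action is zero in levels $\geq-b$ at geometric points. If $\alpha\in S(T)$ has level $\geq\dim T-b$ and $\tau(\alpha)=0$, Lemma \ref{L:spread} gives
$$\alpha=u^{\dim T+1}\alpha\in R_U(T).$$
Since $b$ is arbitrary, the theorem holds for $U^c$.

In general, choose $U'=U^c$ containing $U$, and write $\tau'$ for the map attached to $U'$. Note that $R_{U'}\subset R_U$. If $\tau(\alpha)=0$, then $\tau'(\alpha)$ comes from $(U'\setminus U)_T$ by excision. By Proposition \ref{P:surj} it is a sum of unstable classes $\tau'_\delta(\beta)$. For each of them, choose a polynomial $P$ that is $1$ at $\delta$ and $0$ on the rest of $\Deg_{U'}(\Gamma)$. Then $P(y)\beta\in R_U(T)$, and $\tau'(P(y)\beta)=\tau'_\delta(\beta)$ by \eqref{E:degree}. Subtracting these elements from $\alpha$ leaves an element of $\ker\tau'=R_{U'}(T)$. Hence $\alpha\in R_U(T)$.
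\end{proof}

\subsection{Explicit stability conditions}

\begin{proof}[Proof of Theorem \ref{T:B}]
Put $U=U_m$. The elements (R1)--(R3) lie in $R_U$, by \eqref{E:tails} and by the inequalities for a line bundle on a curve with two smooth components. We must show that they span it.

Let $\Gamma$ be a stable graph, and let $\overline\Gamma$ be the stable graph obtained by forgetting the extra legs. For a biconnected set $Y$ of vertices of $\overline\Gamma$, let $Z_Y$ be the set of vertices of $\Gamma$ lying over $Y$, leaving out those over the edges between $Y$ and $Y^c$. Then $Z_Y$ is biconnected. Let $I$ be the ideal of $\Q[y_v:v\in V(\Gamma)]$ generated by
$$y_{V(\Gamma)}-d,\qquad y_Z\ \ (Z\text{ a tail}),\qquad y_Z(y_Z-1)\ \ (Z\text{ a bridge}),\qquad\prod_{j=m(Y)}^{d-m(Y^c)}(y_{Z_Y}-j).$$
By Remark \ref{R:contract}, $P(y)\beta$ lies in the span of (R1)--(R3) for every $P\in I$. It is enough to show that $I$ contains the ideal of $\Deg_U(\Gamma)$.

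Each variable is an integral combination of the linear forms $y_Z$ appearing above. For a vertex that disappears in $\overline\Gamma$, tails and bridges suffice. For a vertex $v$ of $\overline\Gamma$, we also use $y_{V(\Gamma)}$ and the $y_{Z_Y}$, where $Y$ runs through the connected components of the complement of $v$. Each of these forms satisfies, modulo $I$, a polynomial with simple integer roots. Therefore $I$ is the ideal of a finite set $D$ of integer points.

Let $\delta\in D$, and take a line bundle of multidegree $\delta$ on a curve with dual graph $\Gamma$. It has degree $0$ on every component of every tail. On the chain over an edge of $\overline\Gamma$, it has degree $0$ on all components except at most one, where the degree is $1$. So it is the pullback of a point $(C,L)$ of $\fT$. The corresponding sheaf satisfies $\deg F_Y=\delta(Z_Y)\geq m(Y)$ for all biconnected $Y$. Hence $D\subset\Deg_U(\Gamma)$, which concludes the proof.
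\end{proof}

The same proof applies over any $T$.

\subsection{Fine compactifications and cohomology}

\begin{proof}[Proof of Theorem \ref{T:C}]
Let $J$ be the rigidification of $U=U_m$. The class $\tau(\psi_1)$ is the first Chern class of the Deligne pairing $\langle L,\omega_A\rangle$. The scalar automorphisms act on this line bundle with weight $2g-2+n\neq0$. So the associated $\Gm$-torsor over $U$ is a gerbe over $J$ banded by a finite group, and it has the same rational Chow groups as $J$. By Theorem \ref{T:main}, for every $T$,
\begin{equation}\label{E:rigid}
\CH_*(J_T)\cong S(T)/(R_U(T)+\psi_1\cdot S(T)).
\end{equation}
Here multiplication by $\psi_1$ adds a point and intersects with the class of $\omega_A$ at that point. The isomorphism is induced by a map $\tau_J$, defined like $\tau$ with the classes $\xi_i-\tau(\psi_1)/(2g-2+n)$, which descend to the rigidification. Together with Theorem \ref{T:B}, this proves the first statement.

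In cohomology, $\tau_J$ is a ring homomorphism that kills the relations, by the proofs of Lemma \ref{L:ring} and Proposition \ref{P:degree}. Apply \eqref{E:rigid} with $T=J$. As in the proof of Theorem \ref{T:main}, we get a correspondence $s$ with $\tau_Js_*=\mathrm{id}$. So $\tau_J$ is surjective in cohomology.

Next apply \eqref{E:rigid} with $T=M_k$, and let $\Delta\in S(M_k)$ be the class of the diagonal of $M_k\times_MM_k$. The element $\Delta-s_*\tau_J\Delta$ is killed by $\tau_J$. It is therefore a finite sum $\sum_i\varrho_i(\gamma_i)$, where each $\varrho_i$ is one of the operations (R1)--(R3) or multiplication by $\psi_1$, and $\gamma_i$ is a cycle on some $M_{\Gamma_i}\times_MM_k$. Push this identity forward to the absolute products, which are smooth and proper, and let it act on $\alpha\in H^*(M_k,\Q)$. We obtain
$$\alpha-s_*\tau_J(\alpha)=\sum_i\varrho_i(\gamma_{i*}\alpha).$$
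Thus $\mathrm{id}-s_*\tau_J$ maps the whole cohomological shuffle algebra into the span of the relations. It is the identity on $\ker\tau_J$, so the relations span that kernel.
\end{proof}

\subsection{Applications and future work}

\subsubsection{Varying the polarisation}
For $J=\JgA^{\E,\sigma}$, formula \eqref{E:melo} shows that the polynomial in (R3) is
$$P_Y(t)=(t-m(Y))(t-m(Y)-1)\cdots(t-m(Y)-k_Y+1).$$
Its degree $k_Y$ does not depend on $\E$ or $\sigma$. When $q_Y^\E-k_Y/2$ increases through an integer, $P_Y(t)$ is replaced by $P_Y(t-1)$. The generators, and the relations attached to all other types of subcurves, stay the same. This describes wall crossing for the entire Chow and cohomology rings.

More generally, let $m$ and $m'$ be any two stability conditions of degree $d$. Theorem \ref{T:B} applies to $U_{\min(m,m')}$, which contains both $U_m$ and $U_{m'}$, and to $U_{\max(m,m')}=U_m\cap U_{m'}$. All the restriction maps between these four Chow rings are induced by the identity of $S$, and amount to dropping linear factors from the polynomials in (R3).

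\subsubsection{Tautological relations}
Let $S^{\rm taut}\subset S$ be the subalgebra spanned by the tautological classes. By Theorem \ref{T:B}, an element of $S^{\rm taut}$ that vanishes on $U_m$ is a combination of (R1)--(R3). Our proof gives no control over the classes $\beta$ in such a combination, because Lemma \ref{L:spread} uses arbitrary closed subsets of the base. So we do not settle the following.

\begin{question}
Is the kernel of $S^{\rm taut}\to\CH^*(U_m)$ spanned by the elements {\rm(R1)--(R3)} with $\beta$ tautological?
\end{question}

\begin{thebibliography}{PPSW}

\bibitem[AB]{AB} M. F. Atiyah, R. Bott, \emph{The Yang--Mills equations over Riemann surfaces}, Philos. Trans. Roy. Soc. London Ser. A 308 (1983), 523--615.

\bibitem[BMSY]{BMSY} Y. Bae, D. Maulik, J. Shen, Q. Yin, \emph{The intrinsic cohomology ring of the universal compactified Jacobian over the moduli space of stable curves}, arXiv:2509.05577.

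\bibitem[BMP]{BMP} Y. Bae, S. Molcho, A. Pixton, \emph{Fourier transforms and Abel--Jacobi theory}, arXiv:2506.06116.

\bibitem[Bea]{Bea} A. Beauville, \emph{Sur la cohomologie de certains espaces de modules de fibr\'es vectoriels}, in Geometry and analysis (Bombay, 1992), Tata Inst. Fund. Res., 1995, 37--40.

\bibitem[Beh]{Beh} K. Behrend, \emph{Gromov--Witten invariants in algebraic geometry}, Invent. Math. 127 (1997), 601--617.

\bibitem[BS]{BS} S. Bloch, V. Srinivas, \emph{Remarks on correspondences and algebraic cycles}, Amer. J. Math. 105 (1983), 1235--1253.

\bibitem[Cap]{Cap} L. Caporaso, \emph{A compactification of the universal Picard variety over the moduli space of stable curves}, J. Amer. Math. Soc. 7 (1994), 589--660.

\bibitem[EG]{EG} D. Edidin, W. Graham, \emph{Equivariant intersection theory}, Invent. Math. 131 (1998), 595--634.

\bibitem[ES]{ES} G. Ellingsrud, S. A. Str{\o}mme, \emph{Towards the Chow ring of the Hilbert scheme of $\mathbb P^2$}, J. Reine Angew. Math. 441 (1993), 33--44.

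\bibitem[EP]{EP} E. Esteves, M. Pacini, \emph{Semistable modifications of families of curves and compactified Jacobians}, Ark. Mat. 54 (2016), 55--83.

\bibitem[Fav]{Fava} M. Fava, \emph{Cohomology of the fine compactified universal Jacobians $\overline J_2$ and $\overline J_{2,1}$}, arXiv:2610.01829.

\bibitem[FPV]{FPV} M. Fava, N. Pagani, F. Viviani, \emph{A complete classification of modular compactifications of the universal Jacobian}, arXiv:2603.05455.

\bibitem[Ful]{Ful} W. Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

\bibitem[FM]{FM} W. Fulton, R. MacPherson, \emph{A compactification of configuration spaces}, Ann. of Math. 139 (1994), 183--225.

\bibitem[He]{He} M. He, \emph{Espaces de modules de syst\`emes coh\'erents}, Internat. J. Math. 9 (1998), 545--598.

\bibitem[KP]{KP} J. L. Kass, N. Pagani, \emph{The stability space of compactified universal Jacobians}, Trans. Amer. Math. Soc. 372 (2019), 4851--4887.

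\bibitem[Kee]{Keel} S. Keel, \emph{Intersection theory of moduli space of stable $n$-pointed curves of genus zero}, Trans. Amer. Math. Soc. 330 (1992), 545--574.

\bibitem[Kim]{Kim} S. Kimura, \emph{Fractional intersection and bivariant theory}, Comm. Algebra 20 (1992), 285--302.

\bibitem[Kir]{Kir} F. Kirwan, \emph{The cohomology rings of moduli spaces of bundles over Riemann surfaces}, J. Amer. Math. Soc. 5 (1992), 853--906.

\bibitem[K\"un]{Kun} K. K\"unnemann, \emph{On the Chow motive of an abelian scheme}, in Motives, Proc. Sympos. Pure Math. 55, Part 1, Amer. Math. Soc., 1994, 189--205.

\bibitem[Lar]{Lar} H. Larson, \emph{The Chow ring of the universal Picard stack over the hyperelliptic locus}, arXiv:2404.12607.

\bibitem[LP]{LP} J. Le Potier, \emph{Syst\`emes coh\'erents et structures de niveau}, Ast\'erisque 214 (1993).

\bibitem[Mel]{Melo} M. Melo, \emph{Compactifications of the universal Jacobian over curves with marked points}, arXiv preprint, September 2015.

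\bibitem[MRV]{MRV} M. Melo, A. Rapagnetta, F. Viviani, \emph{Fine compactified Jacobians of reduced curves}, Trans. Amer. Math. Soc. 369 (2017), 5341--5402.

\bibitem[MV]{MV} M. Melo, F. Viviani, \emph{The Picard group of the compactified universal Jacobian}, Doc. Math. 19 (2014), 457--507.

\bibitem[MSV]{MSV} L. Migliorini, V. Shende, F. Viviani, \emph{A support theorem for Hilbert schemes of planar curves, II}, Compos. Math. 157 (2021), 835--882.

\bibitem[MP]{MP} B. Moonen, A. Polishchuk, \emph{Algebraic cycles on the relative symmetric powers and on the relative Jacobian of a family of curves. II}, J. Inst. Math. Jussieu 9 (2010), 799--846.

\bibitem[PT]{PT} N. Pagani, O. Tommasi, \emph{Geometry of genus one fine compactified universal Jacobians}, Int. Math. Res. Not. (2023), 8495--8543.

\bibitem[PPSW]{PPSW} R. Pandharipande, D. Petersen, J. Schmitt, S. Wood, \emph{Universal compactified Jacobians: cohomological invariance and boundary combinatorics}, arXiv:2604.18377.

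\bibitem[Sch]{Sch} A. J. Scholl, \emph{Classical motives}, in Motives, Proc. Sympos. Pure Math. 55, Part 1, Amer. Math. Soc., 1994, 163--187.

\bibitem[Wu]{Wu} Y. Wu, \emph{Support theorem of universal compactified Jacobians}, arXiv:2605.03097.

\end{thebibliography}

\end{document}
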